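\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Otil}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cI}{\mathcal I}

\title{Maximal $k$-Edge-Connected Subgraphs in Weighted Graphs\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the maximal $k$-edge-connected subgraphs of a weighted undirected graph with $m$ edges in $\Otil(m)$ time, for every $k$ and arbitrary integer weights. The previous bound was $\Otil(m\cdot\min\{m^{3/4},n^{4/5}\})$ (Nalam and Saranurak, SODA'23), and almost-linear time was known only for unweighted graphs and small $k$. Our algorithm is randomized. Within the same total time it also maintains the subgraphs under edge deletions. As an application, we compute the \emph{exact} strength of every edge in $\Otil(m\log W)$ time, where $W$ bounds the weights.

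The main tool detects cuts below an exact threshold in a shrinking graph. It locates near-minimum cuts in a sampled graph and evaluates them in the weighted one. Along the way, we maintain minimum cuts of size at most $c$ in a fully dynamic graph with $\poly(c,\log n)$ amortized update time.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, $m\ge n-1$ edges and positive integer weights. It is \emph{$k$-edge-connected} if each of its cuts has weight at least $k$. The inclusion-maximal vertex sets that induce $k$-edge-connected subgraphs partition $V$. We study how fast this partition, the \emph{maximal $k$-edge-connected subgraphs} of $G$, can be found.

The textbook method removes a cut of weight less than $k$ and recurses on both sides. One such cut can be found in near-linear time \cite{Kar00}. Removing it may create new ones, however, and the recursion can have depth $\Omega(n)$, so the method takes $\Otil(mn)$ time.\footnote{$\Otil(\cdot)$ hides factors polylogarithmic in $n$. Arithmetic on weights has unit cost.} For unweighted graphs and small $k$, local cut algorithms reduce the time to roughly $m^{3/2}\poly(k)$ or better \cite{CHI17,FNS20}; see also \cite{GIKP22}. Saranurak and Yuan \cite{SY23} reached almost-linear time for $k=\log^{o(1)}n$, and asked for an almost-linear algorithm in general. For weighted graphs, the best bound we know of is $\Otil(m\cdot\min\{m^{3/4},n^{4/5}\})$, due to Nalam and Saranurak \cite{NS23}.

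\paragraph{Our Results.}
We determine the complexity of the problem up to polylogarithmic factors.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, for any weighted undirected graph $G$ and any $k>0$, computes the maximal $k$-edge-connected subgraphs w.h.p.\ in $\Otil(m)$ time. It also maintains them under any sequence of edge deletions in $\Otil(m)$ total time.
\end{theorem}

The bound depends neither on $k$ nor on the size of the weights. The algorithm is Monte Carlo, and we have not tried to optimize its logarithmic factors or constants, which are large.

The \emph{strength} of an edge \cite{BK02} is the largest $k$ such that the edge lies in a $k$-edge-connected subgraph. The fastest algorithm for exact strengths has been the $\Otil(mn)$-time recursion above, while \cite{NS23} gives a $(1+\epsilon)$-approximation in $\Otil(m\cdot\min\{m^{3/4},n^{4/5}\}/\epsilon)$ time.

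\begin{cor}\label{cor:strength}
If all weights are less than $W$, the exact strengths of all edges can be computed w.h.p.\ in $\Otil(m\log W)$ time.
\end{cor}

\paragraph{Main Technical Contribution: Exact Cut Detection under Deletions.}
Two vertices are in the same \emph{$\kappa$-class} if no cut of weight less than $\kappa$ separates them. A graph is \emph{shrinking} if it goes through \emph{stages}, with a batch of edges and vertices deleted between consecutive stages. Throughout, $\eps=1/4000$.

\begin{theorem}\label{thm:detect}
Let $H$ be a shrinking weighted graph with $m$ edges and a root $r$ that is never deleted, where the deletions are independent of the algorithm's random choices. At each stage, let $D$ be the set of vertices outside the $\kappa$-class of $r$. Suppose that $H$ is $\kappa/(1+\eps)$-edge-connected at every stage and that $D$ is always deleted before the next stage. Then w.h.p.\ we can report $D$ at every stage in $\Otil(m)$ total time.
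\end{theorem}

The threshold $\kappa$ is exact. The connectivity assumption costs little, because we can use $O(\log n)$ increasing thresholds.

\paragraph{Key Technique: Covering Near-Minimum Cuts.}
The algorithm of \cite{NS23} starts a new local search near each deleted edge. We instead use the fact that, under deletions, a near-minimum cut remains near-minimum for as long as both of its sides survive. We cover these cuts by regions that only grow, and keep the exact cut values inside each region up to date. To find new near-minimum cuts we need the following result.

\begin{theorem}\label{thm:dyn}
There is a randomized data structure for an initially empty unweighted multigraph under polynomially many edge insertions and deletions, with $\poly(c,\log n)$ amortized time per operation. Whenever the non-isolated vertices form a connected graph, it returns the edges of a minimum cut of that graph, or reports that every cut has more than $c$ edges. It is correct w.h.p.\ against an adaptive adversary.
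\end{theorem}

For polylogarithmic $c$, the previous update time was $n^{o(1)}$ \cite{EHL26,EHLZ26}.

\paragraph{Related Problems.}
The $k$-classes of $G$, also called its $k$-edge-connected components, can be read from a Gomory--Hu tree in almost-linear time \cite{AKL25}. They need not induce $k$-edge-connected subgraphs. The word ``strength'' is also used for a ratio related to tree packing, whose hierarchy was recently computed in almost-linear time \cite{CS26}; that is a different decomposition. The conditional lower bounds of \cite{NS23} concern single local queries and do not conflict with our results. We do not treat directed graphs or vertex connectivity.

\paragraph{Organization.}
Section~\ref{sec:overview} outlines the algorithm and Section~\ref{sec:prelim} collects basic tools. Section~\ref{sec:dyn} proves Theorem~\ref{thm:dyn}. Section~\ref{sec:cover} covers near-minimum cuts, and Section~\ref{sec:exact} evaluates them exactly. Sections~\ref{sec:detect}, \ref{sec:main} and~\ref{sec:strength} prove Theorem~\ref{thm:detect}, Theorem~\ref{thm:main} and Corollary~\ref{cor:strength}.

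\section{Overview of techniques}\label{sec:overview}

\paragraph{The Framework.}
As in decremental strong connectivity \cite{RZ08}, we choose a random root, follow the part that contains it, and recurse on whatever falls off. Each step removes \emph{all} vertices outside the root's class for the lowest violated threshold. The sequence of graphs is therefore determined by the input and the root, and Theorem~\ref{thm:detect} applies to it.

\paragraph{Locating Cuts.}
Sampling \cite{Kar99} gives an unweighted \emph{skeleton} of connectivity $\Theta(\log n)$, in which every cut of weight less than $\kappa$ is near-minimum. We repeatedly contract near-minimum sets of the skeleton. A contracted set is split again when a cheap cut appears inside it, an idea that we adapt from the boundary-sparse cuts of \cite{HLRW24,EHL26}. Every near-minimum set is then contained in a union of six contracted sets. Random sources and sinks, in the spirit of isolating cuts \cite{LP20}, turn this into growing regions of total volume $\Otil(m)$.

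\paragraph{Evaluating Cuts.}
A region is a growing sequence of nested near-minimum sets. A near-minimum cut in it either lies between two consecutive sets, where we recurse, or crosses one of them, say $S$. In the second case it cuts both $S$ and its complement with about half the minimum cut value. Such \emph{half-cuts} form a chain on each side, so the crossing cuts are entries of a Monge matrix. Monge matrices arise similarly in static minimum cut algorithms \cite{MN20,GMW21}; here we maintain the smallest entry under updates.

\paragraph{Dynamic Minimum Cuts.}
Tree packing \cite{Tho07} reduces Theorem~\ref{thm:dyn} to finding an edge with a small cut in a dynamic tree. We keep only lower bounds on these cuts. When a bound is too low, we raise it with randomly chosen crossing edges. A node of a balanced decomposition of the tree is charged only $O(c\log n)$ times between updates that affect it.

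\section{Preliminaries}\label{sec:prelim}

The notation $\Otil(\cdot)$ and ``w.h.p.'' always refer to the number $n$ of input vertices, even in small auxiliary graphs. We write $\delta(X)$ for the set of edges leaving $X$, and $\vol(X)$ for the sum of the unweighted degrees in $X$. In a shrinking graph, volumes use the initial degrees, and a vertex set is identified with its surviving part. Thus $\delta(X)$ can only lose edges. A data structure works on a stage only after the whole batch has been deleted, and only if its input has changed. Each edge keeps pointers to its copies in the structures that store it.

\subsection{Known tools}

\begin{fact}[\cite{Kar99,Kar00}]\label{fact:karger}
If the edges of a multigraph are sampled independently, and every cut has expected size at least $C\eps^{-2}\log n$ for a large constant $C$, then w.h.p.\ every cut is within a factor $1\pm\eps$ of its expectation. For constant $\alpha$, a connected graph has $O(n^{2\alpha})$ cuts within a factor $\alpha$ of the minimum.
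\end{fact}

\begin{fact}[\cite{AGL22}]\label{fact:classes}
The $\kappa$-classes of a $\kappa/(1+\eps)$-edge-connected weighted graph can be computed w.h.p.\ in near-linear time.
\end{fact}

Precisely, for $0\le\eta\le1/16$, the algorithm of \cite{AGL22} finds in near-linear time the coarsest partition that refines all $(1+\eta)$-approximate minimum cuts with at least two vertices on each side. We compute the minimum cut value $\mu$ by \cite{Kar00}. If $\mu<\kappa$, we take $1+\eta=(\lceil\kappa\rceil-1)/\mu$ and then split off the vertices of weighted degree less than $\kappa$. A majority vote makes the error small in terms of $n$.

A \emph{connectivity structure} \cite{HLT01} maintains the components of a graph under edge updates in $\Otil(1)$ amortized time. With Euler-tour trees, it also gives the total vertex weight of a component, and lists its (marked) vertices in $\Otil(1)$ time each.

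\subsection{Near-minimum cuts}

Fix an integer $a=\Theta(\log n)$ with a large enough constant, and put $\lambda=1000a$. The letter $\Gamma$ denotes a $\lambda$-edge-connected unweighted multigraph. In $\Gamma$, let $d(X)=|\delta(X)|$, and let $e(A,B)$ count the edges between $A$ and $B$. A nonempty proper vertex set $X$ is \emph{tight} if $d(X)\le\lambda+a$, and \emph{light} if $d(X)\le\lambda+7a$. To \emph{tie} two vertices is to add $2\lambda$ parallel edges between them. Both sides of a \emph{bipartition} are nonempty. The next three lemmas are uncrossing facts of the kind used in \cite{Ben95}.

\begin{lemma}\label{lem:basic}
Let $X,Y$ be nonempty vertex sets with $X\cup Y\ne V$.
\begin{enumerate}
\item If $d(X)<2\lambda$, then $\Gamma[X]$ is connected.
\item If $X\cap Y\neq\emptyset$, then $d(X\cap Y)$ and $d(X\cup Y)$ are at most $d(X)+d(Y)-\lambda$.
\item Every bipartition $(A,B)$ of $Y$ has $e(A,B)\ge\lambda-d(Y)/2$.
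\item If $X\ne Y$, then $|\delta(X)\cap\delta(Y)|\le(d(X)+d(Y)-\lambda)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each component of $\Gamma[X]$ contributes at least $\lambda$ to $d(X)$. The second item follows from submodularity. The last two follow from $d(A)+d(B)=d(Y)+2e(A,B)$ and $d(X\triangle Y)=d(X)+d(Y)-2|\delta(X)\cap\delta(Y)|$.
\end{proof}

We represent a light set by its cut set. By the first item, temporarily deleting these edges from a connectivity structure lets us test membership, count vertices and list marked vertices.

\begin{lemma}\label{lem:three}
There are no three light sets that have a common vertex and each contain a vertex outside the other two. Hence the union of any family of light sets with a common vertex equals the union of at most two of them.
\end{lemma}
\begin{proof}
Given such $X_1,X_2,X_3$, let $Y_0$ be their intersection and let $Y_i$ consist of the vertices in $X_i$ alone. An edge between two different sets $Y_j$ leaves two of the $X_i$, and any edge leaving some $Y_j$ leaves at least one. So $4\lambda\le\sum_{j=0}^3d(Y_j)\le\sum_{i=1}^3d(X_i)<4\lambda$, a contradiction. For the second statement, take a minimal subfamily with the same union.
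\end{proof}

Let $B\ne V$ satisfy $d(B)\le1.03\lambda$. A \emph{half-cut} of $B$ is a bipartition $(A,B\setminus A)$ with $e(A,B\setminus A)\le0.6\lambda$. Each of its sides meets at least $0.4\lambda$ edges of $\delta(B)$.

\begin{lemma}\label{lem:chain}
One can choose a side of each half-cut of $B$ so that the chosen sides form a chain.
\end{lemma}
\begin{proof}
Two half-cuts cannot divide $B$ into four nonempty parts, since the $d$-values of the parts would sum to at most $1.03\lambda+2\cdot1.2\lambda<4\lambda$. Three sides cannot be pairwise disjoint, since their $d$-values would sum to at most $1.03\lambda+1.8\lambda<3\lambda$.

Let $A_1$ be an inclusion-minimal side. By the first observation and minimality, every half-cut has a side containing $A_1$; choose that side. If two chosen sides $A,A'$ were not nested, the first observation would make $A_1$, $B\setminus A$ and $B\setminus A'$ pairwise disjoint.
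\end{proof}

\section{Dynamic algorithm for small minimum cuts}\label{sec:dyn}

In this section we prove Theorem~\ref{thm:dyn}. The \emph{cut of a tree edge} $g$ consists of the graph edges whose tree path contains $g$.

A \emph{greedy packing} is a sequence of spanning forests, each of which is minimum when an edge costs the number of earlier forests containing it; ties are broken by a fixed order. Thorup \cite{Tho07} proved that if a connected graph has a cut of at most $c$ edges, then in a greedy packing of $\omega(c^7\log^3n)$ trees some minimum cut is the cut of a tree edge. A greedy packing of $\tau$ forests can be maintained deterministically with $\poly(\tau,\log n)$ amortized time and forest changes per update \cite{TK00,Tho07,HLT01}. It therefore suffices to prove the following.

\begin{lemma}\label{lem:onetree}
Let $T$ be a spanning forest of a dynamic multigraph, changed by links and cuts. In $\poly(c,\log n)$ amortized time per operation, we can w.h.p.\ return the smallest cut of a tree edge, breaking ties by a fixed order of the edges, or report that all these cuts have more than $c$ edges.
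\end{lemma}

Correct answers are determined by the operations, so they reveal no randomness. We may thus assume that the operations are fixed in advance.

\subsection{Segments of tree paths}

We store $T$ in a top tree \cite{AHLT05}. This is a binary hierarchy of height $O(\log n)$ on each tree. Its nodes, the \emph{clusters}, are subtrees. The leaves are single edges, every other cluster is the union of two edge-disjoint children, and the root is the whole tree. A cluster has at most two \emph{boundary vertices}, that is, vertices incident to tree edges outside it. Its \emph{spine} is the path between them, or the boundary vertex if there is only one. A link or cut destroys and creates $O(\log n)$ clusters, and leaves the others and their boundaries unchanged.

For a graph edge $e$ and a cluster $C$, define a set of tree edges $P(e,C)$ as follows. If $C$ contains both endpoints of $e$, it is the tree path of $e$. If $C$ contains exactly one, it is the path from that endpoint to the spine of $C$. Otherwise it is empty. In all cases it is part of the tree path of $e$. The \emph{segments of $e$ owned by $C$} are the nonempty sets
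\[
(P(e,C)\cap A)\setminus P(e,A)\qquad\text{for the children $A$ of $C$.}
\]
If $C$ is a leaf, it owns $P(e,C)$ when this is nonempty. These segments do not change while $C$ exists.

\begin{lemma}\label{lem:segments}
The segments of $e$ partition its tree path, and only $O(\log n)$ clusters own one. The segments owned by one cluster, over all edges $e$, fall into at most four families, each totally ordered by inclusion.
\end{lemma}
\begin{proof}
Let $A$ be a child of $C$. If the spine of $C$ meets $A$, it does so in a path whose ends are boundary vertices of $A$. This path is either one boundary vertex or the whole spine of $A$. It follows that $P(e,A)\subseteq P(e,C)$. At the root, $P(e,C)$ is the whole tree path, so the segments partition that path. A nonempty $P(e,C)$ contains the first or last edge of the path, so $C$ is an ancestor of one of two leaves.

If $A$ contains both endpoints of $e$, then $C$ owns no segment of $e$ in $A$. Otherwise such a segment lies on the spine of $A$. The path $P(e,C)$ stops only at an endpoint of $e$ or on first meeting the spine of $C$. By the first paragraph, the segment therefore reaches an end of the spine of $A$. The choice of child and end gives four nested families.
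\end{proof}

\subsection{Lazy lower bounds}

Give each graph edge an independent uniform \emph{priority} in $[0,1]$. For any tree edge, we can list the $c+1$ edges of smallest priority in its cut, or the whole cut if it is smaller, w.h.p.\ in $\poly(c,\log n)$ time. This is a standard use of linear sketches \cite{AGM12,KKM13}. For each $i=O(\log n)$, every vertex keeps a sparse-recovery sketch, of capacity $O(c+\log n)$, of its edges with priority at most $2^{-i}$. We sum the sketches over a subtree using Euler-tour trees, so that internal edges cancel, and decode at the smallest $i$ possible.

\begin{proof}[Proof of Lemma~\ref{lem:onetree}]
We keep some segments \emph{recorded}, each together with its graph edge. A record is removed when its edge is deleted or its owner is destroyed. Let $\ell(g)$ be the number of records containing the tree edge $g$. By Lemma~\ref{lem:segments}, $\ell(g)$ is at most the size of the cut of $g$. A second dynamic tree maintains $\ell$ under path additions and gives the first minimizer.

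To answer a query, take the first minimizer $g$. If $\ell(g)>c$, report that there is no small cut. Otherwise list the edges of smallest priority in the cut of $g$. For each of them, find its segment containing $g$ by walking up the top tree, and record it if it is not yet recorded. If some record was added, repeat. If none was added, then fewer than $c+1$ edges were listed. They form the whole cut, $\ell(g)$ is its size, and it is the required answer.

It remains to count the records created. Divide the lifetime of a cluster into epochs at the insertions and deletions of edges that have a segment owned by it. Each operation starts $O(\log n)$ epochs. Fix an epoch and one nested family, and order its edges by decreasing length of segment. If the $j$-th edge is recorded because of $g$, then all the first $j$ edges are in the cut of $g$. So its priority is among the $c+1$ smallest of the first $j$. These events are independent and have probabilities at most $(c+1)/j$. Hence w.h.p.\ an epoch creates $O(c\log n)$ records.
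\end{proof}

\section{Covering near-minimum cuts}\label{sec:cover}

The purpose of this section is to prove the following theorem.

\begin{theorem}\label{thm:cover}
Let $\Gamma$ be a shrinking multigraph with $M$ edges that is $\lambda$-edge-connected at every stage, and let $r$ be a vertex that is never deleted. In $\Otil(M)$ total time we can \emph{announce} $\Otil(M)$ light sets avoiding $r$, with the following guarantee w.h.p. At the end of every stage, each tight set avoiding $r$ is contained in an announced set that has lost no vertex since its announcement.
\end{theorem}

We may declare some vertices to be \emph{sinks} by tying them to $r$ at the start. Then announced sets avoid the sinks, and the guarantee holds for tight sets that avoid them.

\subsection{Pieces}

Put $c=\lambda+3a$. We maintain a partition of $V\setminus\{r\}$ into \emph{pieces}, initially singletons. A \emph{sparse split} of a piece $Y$ is a bipartition $(A,B)$ with $d(A),d(B)<d(Y)-a$. At the end of each stage we require:
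\begin{itemize}
\item[(P1)] every piece $Y$ is a singleton or has $d(Y)\le c$;
\item[(P2)] no piece has a sparse split;
\item[(P3)] no union $Z$ of five or more pieces has $d(Z)\le c$.
\end{itemize}
A \emph{local set} is a light union of at most six pieces.

\begin{lemma}\label{lem:local}
Under (P1)--(P3), every tight set $X$ avoiding $r$ is contained in a local set.
\end{lemma}
\begin{proof}
If $X$ splits a piece, then at least $\lambda-c/2$ edges of $\delta(X)$ lie inside that piece. So $X$ splits at most two pieces. For such a piece $Y$, submodularity gives
\[
d(X\cup Y)\le d(X)+d(Y)-d(Y\cap X),\qquad d(X\setminus Y)\le d(X)+d(Y)-d(Y\setminus X).
\]
By (P2), one of the right-hand sides is at most $d(X)+a$. Adding or removing each split piece in turn yields a possibly empty union of pieces $X'$ with $d(X')\le c$. By (P3), $X'$ has at most four pieces. So the union of $X$ with the pieces it splits has at most six. By Lemma~\ref{lem:basic}(2), its $d$-value is at most $\lambda+a+2\cdot3a$.
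\end{proof}

Deletions preserve (P1). They also preserve (P2) for every piece that is not \emph{touched}, that is, has lost no incident edge. To \emph{repair} a piece, we apply sparse splits recursively until none remains. A split lowers $d$ by more than $a$, from a start of at most $\lambda+3a$. So the recursion has depth at most two and produces at most four pieces.

In each stage we first repair the touched pieces. Then, while some $Z$ violates (P3), we merge it into one piece and repair it. Each deleted edge increases the number of pieces by at most six, and each merge with its repair decreases it. Thus there are $O(M)$ merges and splits in total.

\subsection{Finding splits and merges}

\begin{lemma}\label{lem:split}
Given $\delta(Y)$ for a piece with $d(Y)\le c$, we can find a sparse split, or certify that there is none, with $\Otil(1)$ operations of Theorem~\ref{thm:dyn} and of a connectivity structure on $\Gamma$.
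\end{lemma}
\begin{proof}
Call the endpoints in $Y$ of the edges of $\delta(Y)$ its \emph{ports}. Temporarily move these edge ends to $r$, and tie one port to $r$. Every set avoiding $r$ and meeting $V\setminus Y$ still has at least $\lambda$ outgoing edges. So the cuts of size less than $\lambda$ are exactly the bipartitions of $Y$ with fewer than $\lambda$ edges.

For every choice of two pairs of ports, with repetitions allowed, tie both pairs and ask for a minimum cut. If it is a half-cut, both sides are connected by Lemma~\ref{lem:basic}(1). So we can determine the side of each port and test whether the split is sparse. Then undo the changes.

Suppose that $(A,B)$ is a sparse split. It is a half-cut, because $2e(A,B)=d(A)+d(B)-d(Y)<c$. By Lemma~\ref{lem:chain}, the chosen sides of the half-cuts have port sets $P_1\subsetneq\dots\subsetneq P_l$. Here $P_1\neq\emptyset$ and $P_l$ misses a port. Say that $A$ has port set $P_i$. If $i>1$, tie a port of $P_1$ to one of $P_i\setminus P_{i-1}$. If $i<l$, tie a port of $P_{i+1}\setminus P_i$ to one outside $P_l$. The half-cuts that separate no tied pair are exactly those with port set $P_i$. The minimum cut returned therefore divides the ports as $(A,B)$ does and has no more edges, so it is a sparse split.
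\end{proof}

The \emph{kernel} is $\Gamma$ with every piece contracted. A \emph{small set} is a union $S$ of at most four pieces with $d(S)\le c$. To find violations of (P3), we hide the small sets, much as random out-contraction hides singleton cuts \cite{GNT20}. Fix $\Theta(\lambda^2\log n)$ independent random orders of the edges of $\Gamma$. For each order $\pi$, form $K_\pi$ from the kernel by tying the endpoints of the $\pi$-first edge of $\delta(S)$, for every small set $S$.

\begin{lemma}\label{lem:merge}
Every cut of size at most $c$ in some $K_\pi$ gives a violation of (P3). W.h.p., whenever (P3) fails, some $K_\pi$ has such a cut.
\end{lemma}
\begin{proof}
Such a cut separates no tied pair, so its side avoiding $r$ is not small. Conversely, let $Z$ violate (P3), and put $F=\delta(Z)$. By Lemma~\ref{lem:three}, the small sets containing a given piece cover at most seven pieces, so there are at most $64$ of them. Each edge thus leaves at most $128$ small sets. The fractions $q_S=|\delta(S)\cap F|/d(S)$ therefore sum to at most $128c/\lambda$. By Lemma~\ref{lem:basic}(4), each is at most $0.51$.

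Generate $\pi$ from independent uniform edge labels. The event that the first edge of $\delta(S)$ is outside $F$ has probability $1-q_S$. It is increasing in the labels of $F$ and decreasing in all other labels. By Harris's inequality, all these events hold together with probability at least $\prod_S(1-q_S)\ge\exp(-2\sum_Sq_S)=\Omega(1)$. In that case $Z$ has value $d(Z)$ in $K_\pi$.

This event depends only on $F$ and on the at most $128c$ sets $\delta(S)$ that meet it. There are $n^{O(\lambda^2)}$ possible collections of such edge sets satisfying the above bounds on the $q_S$. By a union bound, w.h.p.\ each collection has a successful order. This holds however the pieces were chosen.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We maintain the kernel, with adjacency lists grouped by neighbor, and the list of local sets. By Lemma~\ref{lem:three}, each piece lies in $O(1)$ local sets. Whenever a piece $Y$ is created or touched, we recompute and announce all local sets containing it, and update the ties.

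To recompute them, start from $S=Y$, take $\min\{d(S),\lambda+7a+1\}$ edges of $\delta(S)$, and branch on adding the piece at the other end of each, to depth five. A local set strictly containing $S$ is connected and has at most $\lambda+7a$ outgoing edges, so one of the chosen edges leads into it. The search takes $\Otil(1)$ time. A piece that loses a vertex is touched, so the guarantee follows from Lemma~\ref{lem:local}.

We keep $\Gamma$ and all the $K_\pi$ in the structure of Theorem~\ref{thm:dyn}. Pieces are connected, so a connectivity structure on the edges inside pieces identifies the piece of a vertex. A split takes $\Otil(1)$ time and returns at most $c$ edges to the kernel. For a merge, we search the kernel from the inner end of an edge of $\delta(Z)$. Apart from the edges of $\delta(Z)$, every scanned edge then leaves the kernel. The total time is $\Otil(M)$.
\end{proof}

We will accumulate announced sets as follows.

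\begin{lemma}\label{lem:union}
If $U$ is a union of light sets that contain $s$ and avoid $r$, then $d(U)\le\lambda+14a$. Given $\delta(U)$ and another such set $Z$, we can list $Z\setminus U$ and compute $\delta(U\cup Z)$ in $\Otil(1+\vol(Z\setminus U))$ time.
\end{lemma}
\begin{proof}
The bound follows from Lemmas~\ref{lem:three} and~\ref{lem:basic}(2). Since $Z$ is connected and meets $U$, a search inside $Z\setminus U$ that starts from the edges of $\delta(U)$ finds all of it. (The first set $Z$ is found by a search from $s$.)
\end{proof}

\section{Exact values of near-minimum cuts}\label{sec:exact}

Let $H$ be a shrinking weighted graph. Let $\Gamma$ be a \emph{skeleton} of $H$: it replaces each edge by between $0$ and $2\lambda$ unweighted copies, which are deleted with that edge, and it is $\lambda$-edge-connected at every stage. Values $d(\cdot)$ and tightness refer to $\Gamma$, while weights and volumes refer to $H$. The deletions are independent of the random choices in this section, and the vertices $s$ and $r$ survive throughout.

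\begin{theorem}\label{thm:exact}
Suppose that sets $\{s\}=U_0\subset U_1\subset\cdots$ avoiding $r$ arrive online, with $d(U_\theta)\le1.03\lambda$ for $\theta\ge1$. Each is given by its new vertices and its cut set in $\Gamma$. W.h.p.\ we can maintain a number that
\begin{enumerate}
\item equals $w(\delta(X'))$ for some $X'$ that contains $s$ and avoids $r$, and
\item is at most $w(\delta(X))$ for every tight $X$ that contains $s$ and lies in the latest $U_\theta$.
\end{enumerate}
The total time is near-linear in the volume of all vertices ever supplied.
\end{theorem}

For $s\in A\subseteq A'\not\ni r$, the \emph{interval} $\cI=[A,A']$ is the family of sets $X$ with $A\subseteq X\subseteq A'$. The vertices of $A'\setminus A$ are \emph{free}, and $\vol(\cI)$ is their volume. The sets $A$ and $V\setminus A'$ are the \emph{cores}. An edge between the two cores \emph{passes over} $\cI$. The \emph{inner value} of $X\in\cI$ is the weight of the edges of $\delta(X)$ that do not pass over $\cI$.

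A structure \emph{watches} a subfamily of $\cI$ if, at the end of each stage, it reports the inner value of some set in $\cI$, and this number is at most the inner value of every tight set in the subfamily. Two sets of $\cI$ \emph{cross} if neither contains the other.

\subsection{Dynamic Monge matrices}

A matrix $f$ is \emph{Monge} if $f(i,j)+f(i',j')\le f(i,j')+f(i',j)$ whenever $i<i'$ and $j<j'$.

\begin{lemma}\label{lem:monge}
Let $f$ be an initially zero matrix with $O(n)$ rows and columns. Suppose that each update adds constants to $O(1)$ rectangles and leaves $f$ Monge. We can maintain the minimum entry in $\Otil(1)$ time per update.
\end{lemma}
\begin{proof}
A two-dimensional range-sum structure evaluates any entry in $\Otil(1)$ time. For a dyadic interval $I$ of at least two rows, with halves $I_0<I_1$, the difference
\[
\min_{i\in I_1}f(i,j)-\min_{i\in I_0}f(i,j)
\]
is nonincreasing in $j$. As in \cite{OvL81}, store the first column $\beta(I)$ at which it is negative, or $\infty$ if there is none. Define $\alpha(J)$ symmetrically for dyadic intervals $J$ of columns. Call $(I,J)$ \emph{undecided} if
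\[
\min J<\beta(I)\le\max J\quad\text{and}\quad\min I<\alpha(J)\le\max I.
\]
Each interval belongs to $O(\log n)$ undecided pairs. For each undecided pair, store the position of a minimum of $I\times J$.

For any other pair with more than one entry, $\beta(I)$ or $\alpha(J)$ identifies a half of $I$ or $J$ that contains a minimum. Hence we can find the minimum of any dyadic pair in $O(\log n)$ steps, by halving until we reach an entry or an undecided pair.

The sides of the updated rectangles divide the rows and columns into $O(1)$ blocks. Call a dyadic interval \emph{dirty} if it is not inside one block; there are $O(\log n)$ of these. On a clean $I$, the update adds a function of the column alone, so $\beta(I)$ is unchanged; likewise for $\alpha$. A pair of clean intervals keeps both its status and its minimizer. Recompute $\beta$ and $\alpha$ for dirty intervals bottom-up, by binary search with single-column or single-row queries. Then recompute the $O(\log^2n)$ undecided pairs with a dirty member, in increasing order of $|I||J|$, from the minima of $I_0\times J$ and $I_1\times J$. Initially all breakpoints are $\infty$, so dictionaries avoid any setup cost.
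\end{proof}

\subsection{Cuts that cross a given cut}

\begin{lemma}\label{lem:cross}
Let $S\in\cI=[A,A']$ satisfy $d(S)\le1.03\lambda$. We can watch the sets of $\cI$ that cross $S$ in $\Otil(\vol(\cI))$ total time, even if vertices are added to $A'$ over time.
\end{lemma}
\begin{proof}
Contract each core to one node, and keep only edges with a free endpoint. Let $X\in\cI$ be tight and cross $S$. It induces a bipartition of $S$ and one of $V\setminus S$. By Lemma~\ref{lem:basic}(3), each has at least $0.485\lambda$ edges. Together they have at most $1.001\lambda$, so each has at most $0.52\lambda$.

\emph{Ordering each side.} For $B\in\{S,V\setminus S\}$, we keep an ordered partition of the nodes of $B$ into \emph{layers}, whose proper prefixes are half-cuts. There is initially one layer. A vertex added to $A'$ joins the layer of the core it leaves, and empty layers are dropped.

Store the contracted graph on $B$ in the structure of Theorem~\ref{thm:dyn}, with multiplicity $4$ for edges within a layer and $5$ for edges between layers. A prefix has value at least $5\cdot0.485\lambda>2.4\lambda$. So a cut of value at most $2.4\lambda$ is a half-cut that is not a prefix or suffix. By Lemma~\ref{lem:chain}, it splits exactly one layer, and we refine the order accordingly. We repeat this until there is no such cut.

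We claim that every bipartition with $h\le0.52\lambda$ edges that keeps the core together is then a prefix or suffix. Otherwise it splits one layer. Compare it with an adjacent proper prefix, which has $h'\le0.6\lambda$ edges, and let $\sigma$ be the number of edges they share. The set between the two meets at most $d(B)-(\lambda-h)-(\lambda-h')$ edges of $\delta(B)$, and has $h+h'-2\sigma$ edges to the rest of $B$. Its $d$-value is at least $\lambda$, so
\[
2\sigma\le2(h+h')+d(B)-3\lambda\le0.27\lambda.
\]
Every edge of multiplicity $5$ in the bipartition is shared with one of the at most two adjacent prefixes. Its value is thus at most $4\cdot0.52\lambda+0.27\lambda<2.4\lambda$, a contradiction.

\emph{Locations.} A layer with two neighbors has $d\le1.2\lambda+0.23\lambda$, and any other layer has $d\le0.6\lambda+1.03\lambda$. So layers are connected. A reported cut contains an edge of multiplicity $4$, which identifies the layer being split. Connectivity structures on $B$ and on the edges within layers give the order and sizes of the two parts, and can list either part.

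Give the layers consecutive ranges of positions in $\{1,\dots,n\}$. Each range is at least as long as the number of original vertices in its layer, counting those represented by the core. All nodes of a layer share one \emph{location} in its range, initially the midpoint. At a split, divide the range between the parts. The part whose range does not contain the old location moves to the midpoint of its range. Between two moves of a node, its range shrinks by at least half. So each node moves $O(\log n)$ times.

\emph{Exact values.} Let $f(i,j)$ be the inner value of the set formed by the nodes of $S$ with location at most $i$ and the nodes of $V\setminus S$ with location at most $j$, for $0\le i,j\le n$. An edge within one side contributes a function of one index. An edge $e$ between locations $p$ and $q$ on opposite sides contributes $w(e)\,|\mathbf 1_{i\ge p}-\mathbf 1_{j\ge q}|$. Both kinds of term are Monge and are constant on $O(1)$ rectangles. Add a prohibitive constant to the rows that omit the core $A$ and to the columns that include the other core.

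Maintain this matrix by Lemma~\ref{lem:monge}, along with the three matrices obtained by reversing one or both orders. Their unpenalized entries are inner values of sets in $\cI$, and include every tight set crossing $S$. Each edge is updated $O(\log n)$ times, and there are $O(\vol(\cI))$ splits, which proves the time bound.
\end{proof}

\subsection{Cuts inside a growing sequence}

For a sequence $U_0\subset U_1\subset\cdots$, call the intervals $[U_{\theta-1},U_\theta]$ its \emph{rings}.

\begin{lemma}\label{lem:seq}
Let $A=U_0\subset U_1\subset\cdots$ be sets of $\cI=[A,A']$ that arrive online, with $d(U_\theta)\le1.03\lambda$ for $\theta\ge1$. Given a structure watching each ring, we can watch all sets of $\cI$ contained in the latest $U_\theta$. The additional time is near-linear in the volume of the rings plus the number of edges from $A$ to free vertices.
\end{lemma}
\begin{proof}
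Maintain the inner value of $U_0$ directly. When $U_\theta$ arrives, let $2^i$ be the largest power of two dividing $\theta$. Start Lemma~\ref{lem:cross} for $S=U_\theta$ and the \emph{window} $[U_{\theta-2^i},U_{\theta+2^i}]$, whose upper end grows as further sets arrive. For fixed $i$, the windows have disjoint free sets, so each vertex is free in $O(\log n)$ windows.

Consider a set $X\ne U_0$ to be watched. Let $p$ be largest with $U_p\subseteq X$, and let $q$ be smallest with $X\subseteq U_q$. If $p\ge q-1$, then $X$ lies in a ring. Otherwise $X$ crosses every $U_\theta$ with $p<\theta<q$. Choose such a $\theta$ with the largest $i$. Then $\theta-2^i\le p$ and $q\le\theta+2^i$, so $X$ lies in the window of $\theta$.

To each number reported by a ring or window, we must add the weight of the edges that pass over it but not over $\cI$. Label a vertex with the first $\theta$ for which it is in $U_\theta$, or with $\infty$ if there is none yet. An edge passes over $[U_p,U_q]$ exactly when one label is at most $p$ and the other exceeds $q$. So it passes over a consecutive range of rings, and a consecutive range of windows for each $i$. Keep $O(\log n)$ search trees supporting range addition and global minimum, with value $\infty$ for structures not yet started. An edge is updated only when it is deleted or an endpoint gets a finite label.
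\end{proof}

\subsection{All cuts of an interval}

\begin{lemma}\label{lem:interval}
Suppose that at most $1.03\lambda$ skeleton edges pass over $\cI=[A,A']$, and that they are given. Then w.h.p.\ we can watch all of $\cI$ in $\Otil(\vol(\cI))$ total time.
\end{lemma}
\begin{proof}
Let $V_0$ be the initial set of free vertices, and put $N=|V_0|\ge1$. We grow disjoint sets $U$ and $U^*$, starting from $A$ and $V\setminus A'$. We give the rules for $U$. Those for $U^*$ are the mirror image, with $s$ and $r$ exchanged and sets complemented.

\emph{The algorithm.} Contract the cores in $\Gamma$ to $s$ and $r$. Run $\Theta(\log n)$ independent copies of Theorem~\ref{thm:cover} on this graph, each with nine sinks drawn independently and uniformly from $V_0$. \emph{Accept} an announced set $Z$ if it contains $s$ and at most $0.9N$ free vertices. For an accepted $Z$, compute $U'=U\cup Z$ by Lemma~\ref{lem:union}.
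\begin{itemize}
\item If $U'\cap U^*=\emptyset$, replace $U$ by $U'$.
\item Otherwise replace $U$ by $U'\setminus U^*$, and \emph{stop} growing both sets. Start Lemma~\ref{lem:cross} on all of $\cI$, once for $S=U'$ and once for $S=V\setminus U^*$.
\end{itemize}
In the second case $U^*$ has already grown, so both $d(U')$ and $d(U^*)$ are at most $\lambda+14a$. Hence $d(U'\setminus U^*)\le\lambda+28a\le1.03\lambda$. Apply Lemma~\ref{lem:seq} to the successive distinct values of $U$, and its mirror image to those of $U^*$. Watch their rings recursively. The skeleton edges passing over a ring are in the cut set of its newer end, so the hypothesis holds. Report the least number obtained.

\emph{Correctness before stopping.} Fix a stage and a tight $X\in\cI$. By symmetry, assume that $X$ has at most $N/2$ free vertices. We show that w.h.p.\ $X\subseteq U$.

In one copy, the sinks avoid $X$ with probability at least $2^{-9}$. Condition on this, so that they are uniform in $V_0\setminus X$, and draw a tenth point from the same distribution. By Lemma~\ref{lem:three}, at most two of the ten points lie in a light set that contains $s$ and none of the other nine points. By symmetry, the tenth point does so with probability at most $1/5$. So the union of all light sets containing $s$ and no sink has, in expectation, at most $N/5$ free vertices outside $X$. With probability at least $1/2$, it has at most $0.4N$.

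In that case the announced set containing $X$ has at most $0.9N$ free vertices. It has lost no vertex since its announcement, so it was accepted. W.h.p.\ some copy succeeds. By Fact~\ref{fact:karger}, we can take a union bound over all stages and tight sets.

\emph{Correctness after stopping.} The set $U'\cap U^*$ never becomes empty. Indeed, at the time of stopping, the cut sets of $U'$ and $U'\setminus U^*$ share fewer than $\lambda$ edges, by Lemma~\ref{lem:basic}(4). If the two sets later coincided, only those edges could leave them, contradicting $\lambda$-edge-connectivity.

Now let $X\in\cI$ cross neither $U'$ nor $V\setminus U^*$. If $X\supseteq V\setminus U^*$, the mirrored sequence watches it. Otherwise $X\subseteq V\setminus U^*$, so $X$ does not contain $U'$. Then $X\subseteq U'\setminus U^*=U$, and the first sequence watches it.

\emph{Time.} Outside the recursive calls we spend $\Otil(\vol(\cI))$ time. The rings of the two sequences have pairwise disjoint free sets, each of size at most $0.9N$. The recursion therefore has depth $O(\log n)$, and the total volume at each depth is at most $\vol(\cI)$. When $N=1$, no ring is created.
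\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Apply Lemma~\ref{lem:seq} to $[\{s\},V\setminus\{r\}]$, watching its rings by Lemma~\ref{lem:interval}. Add the weight of the edges between $s$ and $r$ to the result.
\end{proof}

\section{Detecting cuts in a shrinking graph}\label{sec:detect}

We now prove Theorem~\ref{thm:detect}.

\subsection{The skeleton and the regions}

Put $p=\lambda(1+\eps)/((1-\eps)\kappa)$. Independently for each edge $e$, round $p\,w(e)$ up or down to an integer with the same expectation. Give $e$ that many copies in $\Gamma$, but at most $2\lambda$. Apply Fact~\ref{fact:karger} to each stage, before this cap. W.h.p.\ $\Gamma$ is always $\lambda$-edge-connected, and every cut of weight less than $\kappa$ has
\[
d(X)\le\lambda(1+\eps)^2/(1-\eps)\le\lambda+a,
\]
so it is tight. The cap preserves both properties. Fix such a skeleton.

For each power of two $\nu\le4m$, run $\Theta(\log n)$ independent \emph{trials}. In a trial, each vertex $v\ne r$ is a sink with probability $1-e^{-\deg(v)/\nu}$, and independently a \emph{source} with the same probability. Run Theorem~\ref{thm:cover} with these sinks. The \emph{region} $R_s$ of a source $s$ is the union of the announced sets that contain $s$. We maintain it by Lemma~\ref{lem:union} and pass its successive values to Theorem~\ref{thm:exact}. These structures are discarded when $s$ is deleted.

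\begin{lemma}\label{lem:regions}
W.h.p.\ in every trial, each announced set contains $O(\log n)$ sources, and $\sum_s\vol(R_s)=O(m\log^2n)$, counting all vertices that ever enter a region.
\end{lemma}
\begin{proof}
Over all stages there are polynomially many light sets, and they do not depend on the trial. A set $X$ avoiding $r$ has no sink with probability $e^{-\vol(X)/\nu}$. Hence w.h.p.\ every light set avoiding $r$ and the sinks has volume $O(\nu\log n)$ and contains $O(\log n)$ sources. Also, there are $O(m/\nu+\log n)$ sources in all.

For a vertex $v$, let $N(v)$ be the union of all such light sets that contain $v$ at the last stage in which $v$ is present. By Lemma~\ref{lem:three}, $N(v)$ also has volume $O(\nu\log n)$ and $O(\log n)$ sources. Suppose that $v$ enters $R_s$. The announced set containing both vertices stays light as long as both survive. So $v\in N(s)$ or $s\in N(v)$, according to which is deleted first. Therefore
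\[
\sum_s\vol(R_s)\le\sum_s\vol(N(s))+\sum_v\deg(v)\cdot O(\log n)=O(m\log^2n).\qedhere
\]
\end{proof}

\subsection{Reporting the separated vertices}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
At each stage, a source $s$ \emph{fires} if the number maintained for it is less than $\kappa$. We then contract $V\setminus R_s$ to one vertex and compute the $\kappa$-classes by Fact~\ref{fact:classes}. We report all vertices outside the class of the contracted vertex. Since $r\notin R_s$, every reported vertex is in $D$.

Conversely, for each stage and each $v\in D$, fix a set $X\ni v$ avoiding $r$ with $w(\delta(X))<\kappa$. Choose $\nu$ with $\nu/2<\vol(X)\le\nu$. In each trial for $\nu$, the set $X$ contains a source and no sink with probability at least $e^{-1}(1-e^{-1/2})$. So w.h.p.\ this happens in some trial, say with source $s$. As $X$ is tight, Theorem~\ref{thm:cover} gives $X\subseteq R_s$, and Theorem~\ref{thm:exact} makes $s$ fire. The cut $X$ survives the contraction, so $v$ is reported.

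A source that fires is in $D$, by the first item of Theorem~\ref{thm:exact}. It is then deleted, so it fires at most once, at a cost of $\Otil(\vol(R_s))$. By Lemma~\ref{lem:regions}, each of the $O(\log^2n)$ trials takes $\Otil(m)$ time in total.
\end{proof}

\section{$\Otil(m)$ algorithm for maximal $k$-edge-connected subgraphs}\label{sec:main}

This section proves Theorem~\ref{thm:main}. Put $\kappa_0=k/m$ and $\kappa_i=\min\{k,(1+\eps)^i\kappa_0\}$, so that $\kappa_L=k$ for some $L=O(\log n)$. Call an edge \emph{heavy} if its weight is at least $\kappa_0$.

\subsection{A canonical splitting process}

Start with the single part $V$. Apply the following rule to the graph $H$ induced by each part for as long as possible, both initially and after every deletion from the input.
\begin{enumerate}
\item If the heavy edges do not connect $H$, split the part into their components.
\item Otherwise, if $H$ is not $k$-edge-connected, take the least $i$ for which it is not $\kappa_i$-edge-connected, and split the part into the $\kappa_i$-classes of $H$.
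\end{enumerate}
In the second case $i\ge1$, because the heavy edges connect $H$. Thus $H$ is $\kappa_i/(1+\eps)$-edge-connected.

\begin{lemma}\label{lem:process}
Whenever the rule no longer applies, the parts are the maximal $k$-edge-connected subgraphs.
\end{lemma}
\begin{proof}
Each part is then $k$-edge-connected. In both cases of the rule, any two vertices that get separated lie on opposite sides of a cut of $H$ of weight less than $k$. So a $k$-edge-connected subgraph is never split. A subgraph that is $k$-edge-connected now was also so before the deletions, and hence still lies in one part.
\end{proof}

\subsection{Runtime analysis}

An \emph{instance} is given a part and its current induced graph $H$. Its \emph{size} is the number of vertices plus edges. It picks one of these elements uniformly at random, and takes that vertex, or an endpoint of that edge, as its root $r$. It then follows the part containing $r$. Every other part that is split off starts a new instance.

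\begin{lemma}\label{lem:instance}
W.h.p.\ an instance can be simulated in time near-linear in its size.
\end{lemma}
\begin{proof}
For the first rule, keep the heavy edges in a connectivity structure. Every component that newly separates from $r$ contains an endpoint of a deleted edge, so we can find and list these components.

For the second rule, keep one copy of Theorem~\ref{thm:detect} for each $\kappa_i$ with $i\ge1$. After a change, and once the heavy edges connect $H$, consult the copies in increasing order until one reports a nonempty set $D$. When a copy is consulted, it receives all deletions since its previous stage as one batch. At that moment $H$ is $\kappa_{i-1}$-edge-connected, and any set it reports is removed at once. Its sequence of graphs in the canonical process depends only on the input and on $r$. So Theorem~\ref{thm:detect} applies, and w.h.p.\ the simulation agrees with that process throughout.

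To divide $D$ into classes, contract $V(H)\setminus D$ and use Fact~\ref{fact:classes}. No cut of weight less than $\kappa_i$ splits the class of $r$, so the contraction preserves the classes. This costs $\Otil(\vol(D))$, and each vertex is removed from the instance only once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let the input deletions be fixed in advance. The parts that descend from an instance form a laminar family that does not depend on its root. Those containing more than half of the instance's initial elements form a chain. With probability at least $1/2$, the root lies in the smallest part of this chain. In that case every instance it starts has at most half its size. Hence w.h.p.\ every vertex and edge belongs to $O(\log n)$ instances. Lemmas~\ref{lem:process} and~\ref{lem:instance} give the theorem.

Finally, the correct partition is determined by the graph. An adversary who sees only the partition learns nothing about the random choices, so the deletions may also be adaptive.
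\end{proof}

\section{Computing edge strength}\label{sec:strength}

\begin{proof}[Proof of Corollary~\ref{cor:strength}]
Strengths are integers in $[1,mW]$. We search for all of them at once. A subproblem consists of a graph $J$ without isolated vertices and a range $[l,u]$. Each edge of $J$ has the same strength in $J$ as in $G$, and this strength lies in the range. If $l=u$, we are done. Otherwise apply Theorem~\ref{thm:main} to each component of $J$ with $k=\lceil(l+u)/2\rceil$.

An edge inside a resulting part has strength at least $k$. Any subgraph witnessing its strength lies inside that part, so we recurse on the part with range $[k,u]$.

The remaining edges have strength less than $k$. Contract every part, keeping parallel edges. For $k'\le k$, the image of a $k'$-edge-connected subgraph is $k'$-edge-connected. Conversely, the preimage of a $k'$-edge-connected subgraph is $k'$-edge-connected, since a cut of weight less than $k'$ cannot split a part. So the contraction preserves the strengths of these edges, and we recurse on the contracted graph with range $[l,k-1]$.

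The recursion has depth $O(\log(mW))$, and the subproblems at each depth are edge-disjoint. The total time is $\Otil(m\log W)$.
\end{proof}

\begin{thebibliography}{AHLT05}\small
\bibitem[AGL22]{AGL22} S.~Apers, P.~Gawrychowski, T.~Lee. Finding the KT partition of a weighted graph in near-linear time. APPROX/RANDOM 2022.
\bibitem[AGM12]{AGM12} K.~J.~Ahn, S.~Guha, A.~McGregor. Analyzing graph structure via linear measurements. SODA 2012.
\bibitem[AHLT05]{AHLT05} S.~Alstrup, J.~Holm, K.~de~Lichtenberg, M.~Thorup. Maintaining information in fully dynamic trees with top trees. ACM Trans.\ Algorithms, 2005.
\bibitem[AKL+25]{AKL25} A.~Abboud, R.~Kyng, J.~Li, D.~Panigrahi, M.~Probst Gutenberg, T.~Saranurak, W.~Yuan, W.~Yuan. Deterministic almost-linear-time Gomory--Hu trees. arXiv:2507.20354.
\bibitem[Ben95]{Ben95} A.~Bencz\'ur. A representation of cuts within 6/5 times the edge connectivity with applications. FOCS 1995.
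\bibitem[BK02]{BK02} A.~Bencz\'ur, D.~Karger. Randomized approximation schemes for cuts and flows in capacitated graphs. arXiv:cs/0207078.
\bibitem[CHI+17]{CHI17} S.~Chechik, T.~D.~Hansen, G.~Italiano, V.~Loitzenbauer, N.~Parotsidis. Faster algorithms for computing maximal 2-connected subgraphs in sparse directed graphs. SODA 2017.
\bibitem[CS26]{CS26} K.~Chandrasekaran, H.~Sagar. Canonical cut hierarchy in almost-linear time via reduction to max-flow. arXiv:2611.08466.
\bibitem[EHL26]{EHL26} A.~El-Hayek, M.~Henzinger, J.~Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026.
\bibitem[EHLZ26]{EHLZ26} A.~El-Hayek, M.~Henzinger, D.~R.~Lolck, D.~W.~Zheng. Fully dynamic exact minimum cut in graphs with low edge connectivity. arXiv:2612.37916.
\bibitem[FNS+20]{FNS20} S.~Forster, D.~Nanongkai, T.~Saranurak, L.~Yang, S.~Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. SODA 2020.
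\bibitem[GIKP22]{GIKP22} L.~Georgiadis, G.~Italiano, E.~Kosinas, D.~Pattanayak. On maximal $k$-edge-connected subgraphs of undirected graphs. arXiv:2211.06521.
\bibitem[GMW21]{GMW21} P.~Gawrychowski, S.~Mozes, O.~Weimann. A note on a recent algorithm for minimum cut. SOSA 2021.
\bibitem[GNT20]{GNT20} M.~Ghaffari, K.~Nowicki, M.~Thorup. Faster algorithms for edge connectivity via random 2-out contractions. SODA 2020.
\bibitem[HLRW24]{HLRW24} M.~Henzinger, J.~Li, S.~Rao, D.~Wang. Deterministic near-linear time minimum cut in weighted graphs. SODA 2024.
\bibitem[HLT01]{HLT01} J.~Holm, K.~de~Lichtenberg, M.~Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J.~ACM, 2001.
\bibitem[Kar99]{Kar99} D.~Karger. Random sampling in cut, flow, and network design problems. Math.\ Oper.\ Res., 1999.
\bibitem[Kar00]{Kar00} D.~Karger. Minimum cuts in near-linear time. J.~ACM, 2000.
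\bibitem[KKM13]{KKM13} B.~Kapron, V.~King, B.~Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.
\bibitem[LP20]{LP20} J.~Li, D.~Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
\bibitem[MN20]{MN20} S.~Mukhopadhyay, D.~Nanongkai. Weighted min-cut: sequential, cut-query, and streaming algorithms. STOC 2020.
\bibitem[NS23]{NS23} C.~Nalam, T.~Saranurak. Maximal $k$-edge-connected subgraphs in weighted graphs via local random contraction. SODA 2023; arXiv:2302.02290.
\bibitem[OvL81]{OvL81} M.~Overmars, J.~van Leeuwen. Maintenance of configurations in the plane. J.~Comput.\ Syst.\ Sci., 1981.
\bibitem[RZ08]{RZ08} L.~Roditty, U.~Zwick. Improved dynamic reachability algorithms for directed graphs. SIAM J.~Comput., 2008.
\bibitem[SY23]{SY23} T.~Saranurak, W.~Yuan. Maximal $k$-edge-connected subgraphs in almost-linear time for small $k$. ESA 2023; arXiv:2307.00147.
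\bibitem[Tho07]{Tho07} M.~Thorup. Fully-dynamic min-cut. Combinatorica, 2007.
\bibitem[TK00]{TK00} M.~Thorup, D.~Karger. Dynamic graph algorithms with applications. SWAT 2000.
\end{thebibliography}

\end{document}
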